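\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Av}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Eis}{{\rm Eis}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Subconvexity bounds for $\GL(2)$,\\ uniform in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $K$ be a number field of degree $d$, whose discriminant has
absolute value $D$, and let $\pi$ be a cuspidal automorphic
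representation of $\GL_2$ over $K$, with conductor $\fq$ and unitary
central character $\omega$. Then
\[L(s,\pi)=\sum_{\fm}\lambda_\pi(\fm)N\fm^{-s}\]
is an Euler product of degree $2d$ over the rationals. It extends to an
entire function, and has a functional equation with gamma factor
\[\prod_{v|\infty}\Gamma_v(s+\mu_{v,1})\Gamma_v(s+\mu_{v,2}),\]
where $\Gamma_v(s)$ is $\pi^{-s/2}\Gamma(s/2)$ for real $v$ and
$2(2\pi)^{-s}\Gamma(s)$ for complex $v$. Its analytic conductor is
\[C=D^2N\fq\prod_{v|\infty}C_v^{[K_v:\R]},\qquad
C_v=(1+|\mu_{v,1}|)(1+|\mu_{v,2}|).\]

The convexity bound states that $L(1/2,\pi)\ll C^{1/4+\ep}$, and
Heath-Brown \cite{HB} showed how the Euler product allows one to
dispense with the $\ep$ in such estimates. The implied constant here
involves $K$ only through its degree. Michel and Venkatesh
\cite[Theorems 1.1 and 1.2]{MV} saved a power of $C$, but at the cost
of a power of $D$. They proved that
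\begin{equation}\label{mv}
L(1/2,\pi)\ll_d D^{A}C^{1/4-\delta_0}
\end{equation}
for some $\delta_0>0$ and $A=A(d)>0$. This is weaker than convexity
unless $C$ exceeds a large power of $D$. It gives nothing, for example,
for Hilbert or Bianchi modular forms of level one and fixed weight, for
which $C\asymp D^2$. We shall show that the factor $D^A$ may be dropped.

\begin{theorem}\label{t1}
For every $d$ there is a $\delta>0$ such that
\[L(1/2,\pi)\ll_d C^{1/4-\delta}\]
for all number fields $K$ of degree $d$ and all $\pi$ as above.
\end{theorem}

The points $1/2+it$ are included, since one may twist $\pi$ by
$|\det|^{it}$. The theorem also bears on fixed forms over $\Q$. An
elliptic curve $E/\Q$ is modular over every totally real field, by
Dieulefait \cite{Di}, and so $L(1,E/K)\ll_{E,d}D^{1/2-2\delta}$ for all
totally real $K$ of degree $d$, whatever their Galois group.

We use the recent quasi-Riemann hypothesis, in the following form.
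\emph{For every number field $K$ one has $\zeta_K(s)\neq 0$ when
$\Re(s)>31/32$.} This is due to Cureton and Thorner \cite{CT},
extending the result of OpenAI \cite{OAI} for Dirichlet $L$-functions,
and Liu \cite{Liu} has replaced $31/32$ by a number slightly below
$7/8$. These papers are still preprints, and we therefore separate out
the statement that we prove here, which does not depend on them.

\begin{theorem}\label{t2}
Let $0<\eta\le 1/4$, and suppose that $\zeta_K(s)\neq 0$ for
$\Re(s)>1-2\eta$. Then
\[L(1/2,\pi)\ll_{d,\eta,\ep}C^{1/4+\ep}D^{-\eta/(960(d+7))}.\]
\end{theorem}

To obtain Theorem \ref{t1} one uses (\ref{mv}) when
$D^A\le C^{\delta_0/2}$, and Theorem \ref{t2} with $\eta=1/64$
otherwise. Nothing is assumed about the zeros of $L(s,\pi)$, or about
Hecke characters of infinite order. We have not tried to optimize the
exponent, and we do not treat the Rankin--Selberg convolutions which are
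also covered in \cite{MV}.
\bigskip

Yang \cite{Y1} has recently shown that one may take any
$\delta_0<1/120$ in (\ref{mv}), again with polynomial dependence on $D$.
We know of no earlier subconvex bound for general forms of level one
over a varying field, even a quadratic one.

Our argument starts from a Rankin--Selberg integral, with test vectors
like those in \cite{MV}. It then passes to a cubic moment of
non-negative central values, as in Conrey and Iwaniec \cite{CI}.
Motohashi \cite{Mo} discovered that such a moment is dual to a fourth
moment on $\GL_1$. Versions over number fields are given in \cite{MV}
and by Nelson \cite{Ne} and Wu \cite{Wu}, and we follow Wu in using a
theta series on $2\times 2$ matrices. That an amplifier in the
discriminant aspect needs a supply of small prime ideals is familiar
from Duke, Friedlander and Iwaniec \cite{DFI}; see also Yang \cite{Y2}.

Two further observations make the proof work. The first is
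Lemma \ref{l3}, which says that all the Hecke characters of small
conductor, taken together, contribute no more to the fourth moment than
convexity would allow for just one of them. This leaves room for an
amplifier supported on primes, but not for one supported on their
squares. The second is the inequality (\ref{pos}), which makes the
squares unnecessary.
\bigskip

We need some notation and standard facts. Implied constants may depend
on $d,\eta$ and $\ep$, and we may assume that $D$ is large. We write
$F_1\lesssim F_2$ to mean that $F_1\ll D^\ep F_2$ for every $\ep>0$. The
letter $c$ denotes positive constants depending only on the signature of
$K$, and $\tau(\fm)$ is the divisor function. A star indicates that an
$L$-function has been multiplied by its gamma factor, with no power of
the conductor.

The hypothesis of Theorem \ref{t2} gives
\begin{equation}\label{lind}
\left|\frac{s-1}{s+1}\zeta_K(s)\right|^{\pm1}\ll (D(1+|s|))^\ep
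\qquad(\Re(s)\ge 1-\eta),
\end{equation}
by Littlewood's argument with the Borel--Carath\'eodory and three
circles theorems. The functional equation and the Phragm\'en--Lindel\"of
theorem then yield
\begin{equation}\label{zsub}
\zeta_K(1/2+it)\lesssim D^{1/4-\eta/2}(1+|t|)^d.
\end{equation}
We put $P=D^{\eta/20}$, and let $\fl,\fl'$ run over the prime ideals
with norm in $(P,2P]$. By the explicit formula their number $R$
satisfies $P\lesssim R\ll P$.

We also have
\begin{equation}\label{rs}
\sum_{N\fm\le x}|\lambda_\pi(\fm)|^2\ll xC^\ep,\qquad
|\lambda_\pi(\fm)|\le\tau(\fm)N\fm^{1/9}.
\end{equation}
The second bound follows from Blomer and Brumley \cite{BB}. For the
first we recall the argument of Li \cite{Li}, to show that it is uniform
in $K$. The function $\Pi(s)=L(s,\pi\times\tilde\pi)$ has conductor
$C^{O(1)}$, and $\log\Pi(s)=\sum b_nn^{-s}$ with $0\le b_n\ll n$. At
$s_0=1+1/\log C$ the Hadamard product gives
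$-\Pi'(s_0)/\Pi(s_0)\ll\log C$. Thus
$\log\Pi(s_0)\ll y+\log C/\log y$ for any $y\ge2$, and so
$\Pi(s_0)\ll C^\ep$. This suffices when $x\le C^{O(1)}$. For larger $x$
one notes that the coefficients of $\Pi$, weighted by $e^{-n/x}$, have
sum $x\,{\rm Res}_{s=1}\Pi(s)+O(x^{1/2}C^{O(1)})$, and that the case
already treated shows the residue to be $O(C^\ep)$.

Let $\A$ be the adele ring of $K$, with its standard additive character
$e(x)$ and self-dual measure. Let $\partial$ be a finite idele
generating the different, so that $|\partial|=1/D$. Let $\phi_0$ be the
product of the characteristic functions of the rings $\OO_v$ and the
standard Gaussians at infinity. Its Fourier transform is
$D^{-1/2}\phi_0(\partial x)$. We normalize $d^\times t$ so that each
$\OO_v^\times$ has measure $1$ and Tate's integral
\[Z(\phi,\chi,s)=\int_{\A^\times}\phi(t)\chi(t)|t|^sd^\times t\]
satisfies $Z(\phi_0,1,s)=\zeta_K^*(s)$. The quotient measure on
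$\A^\times/K^\times$ is then $h\Av_{|t|=r}\,dr/r$, where $\Av$ is the
mean over idele classes of norm $r$ and
$h=D^{1/2}{\rm Res}_{s=1}\zeta_K^*(s)$. By (\ref{lind}) we have
$D^{1/2}\lesssim h\lesssim D^{1/2}$.

A \emph{character} will mean a unitary character $\chi$ of
$\A^\times/K^\times$ with $\chi_v=|\cdot|_v^{it_v}$ at every infinite
place. We call it principal if $\chi=|\cdot|^{it}$. We write $d\chi$ for
the measure which is $dt$ along each line $\chi|\cdot|^{it}$.

If $|t|\ge1$, the points $\alpha t$ with $\alpha\in K$ which are integral
at all finite places have archimedean components spaced $\gg|t|^{1/d}$
apart. Hence
\begin{equation}\label{gap}
\sum_{\alpha\in K^\times}\phi_0(\alpha t)\ll\exp(-c|t|^{2/d})
\qquad(|t|\ge1).
\end{equation}
Poisson summation now gives
$\sum_\alpha\phi_0(\alpha t)\ll D^{-1/2}|t|^{-1}$ for $|t|\le1/D$. The
sum decreases when $t$ is dilated at infinity, so that it is
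$O(D^{1/2})$ for $|t|\ge1/D$. Now let $\beta=\phi_0*\phi_0$ be the
multiplicative convolution. This is a divisor function times a product
of $K_0$-Bessel functions, whence
$\beta(t)\ll|t|^{-\ep}\sum_{j\ge1}e^{-j}\phi_0(t/j_\infty)$, with
$j_\infty$ denoting $j$ embedded at the infinite places. Therefore
\begin{equation}\label{beta}
\sum_{\alpha\in K^\times}\beta(\alpha t)\ll
|t|^{-\ep}(D^{1/2}+D^{-1/2}|t|^{-1}).
\end{equation}

For the spectral theory we refer to Gelbart and Jacquet \cite{GJ}. We
give $X=\PGL_2(K)\backslash\PGL_2(\A)$ and the standard maximal compact
subgroup $\KK$ their probability measures. We put
\[n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\]
and define the height of $g=n(x)a(y)k$, with $k\in\KK$, to be
$Y(g)=|y|$. Let $\Eis(f)(g)=\sum_\gamma f(\gamma g)$, where $\gamma$
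runs over $\PGL_2(K)$ modulo upper triangular matrices on the left. For
two distinct cosets Hadamard's inequality gives
\begin{equation}\label{had}
Y(\gamma g)Y(\gamma'g)\le1.
\end{equation}
For unramified $\chi$ we write $E(g,\chi,s)=\Eis(\chi(y)|y|^s)$. The
constant term of $E(g,1,s)$ is $Y^s+\theta(s)Y^{1-s}$, where
$\theta(s)=D^{-1/2}\zeta_K^*(2s-1)/\zeta_K^*(2s)$. If $\kappa\asymp h/D$
is the residue of $\theta(s)$ at $s=1$ then
\begin{equation}\label{unf}
\int_X\Eis(f)=\kappa\int_0^\infty\Av_{|y|=Y}\int_{\A/K}\int_{\KK}
f(n(x)a(y)k)\,dk\,dx\,\frac{dY}{Y^2}.
\end{equation}

We shall work with the real-valued function
\[\E(g)=D^{1/4}\lim_{s\to1/2}\zeta_K^*(2s)E(g,1,s)=\E_0(Y)+\E_1(g).\]
Here $\E_0(Y)=Y^{1/2}(c_0+c_1\log Y)$ is the constant term, with
$c_0,c_1\lesssim D^{1/4}$, and
\[\E_1(g)=\sum_{\alpha\in K^\times}W_\E(a(\alpha)g),\qquad
W_\E(n(x)a(y)k)=D^{1/4}|\partial y|^{1/2}\beta(\partial y)e(x).\]
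By (\ref{beta}) we have
\begin{equation}\label{pt}
|\E_0(Y)|+|\E_1(g)|\lesssim D^{1/4}(Y+Y^{-1})^{1/2+\ep}.
\end{equation}
Moreover, for unramified $\chi$ and $\Re(s)>1$, Ramanujan's identity and
its archimedean counterparts give
\begin{equation}\label{ram}
\int_{\A^\times}W_\E(a(y))^2\chi(y)|y|^{s-1}d^\times y
=c\,\overline{\chi(\partial)}D^{s-1/2}
\frac{L^*(s,\chi)^4}{L^*(2s,\chi^2)}.
\end{equation}
\bigskip

Theorem \ref{t2} will be deduced from a bound for the fourth moment of
$\E$ away from the cusp. The exponent $1/2$ would correspond to
convexity.

\begin{lemma}\label{l1}
Let $\Delta=D^{-1/20}$, and let $X_0$ be the set of $g\in X$ such that
$Y(\gamma g)\le\Delta$ for every $\gamma$. Then
\[\int_{X_0}\E^4\lesssim D^{1/2-\eta/240}.\]
\end{lemma}

During the deduction we allow $\lesssim$ to hide a factor $C^\ep$. Let
$U^{d+7}=D^{\eta/240}$. We take the cusp form
$\varphi(g)=\sum_{\alpha\in K^\times}W(a(\alpha)g)$ in $\pi$ which is
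the newvector at every finite place and has
\[W(a(y))=D^{1/4}\frac{\lambda_\pi(\fm)}{N\fm^{1/2}}
\prod_{v|\infty}w_v(y_v).\]
Here $\fm$ is the ideal of $\partial y$, and the $w_v\ge0$ are fixed
non-zero elements of $C_c^\infty(K_v^\times)$, a space contained in every
Kirillov model. We have $\varphi(gk)=\omega(k)\varphi(g)$ for $k$ in the
usual group $K_0(\fq)$, where $\omega(k)=\prod_{v|\fq}\omega_v(k_{22})$.

The norm on the Kirillov model given by $L^2(K_v^\times)$ is invariant
under $\GL_2(K_v)$. Let $W'$ be obtained from $W$ by changing its
component at the places dividing $\fq\infty$ to one of norm
$\lesssim\xi$. On summing first over the ideals coprime to $\fq$, we
find from (\ref{rs}) that
\begin{equation}\label{mass}
\int_{Y\le|y|\le2Y}|W'(a(y))|^2d^\times y\lesssim\xi^2D^{1/2}
\end{equation}
for every $Y>0$. This holds with $\xi=1$ for the translates of $W$ by
$\KK$ and by $\GL_2(K_\infty)$.

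At a real place the basis elements $E_{11}$ and $E_{12}$ of the Lie
algebra act on the Kirillov model as $y\,d/dy$ and as multiplication by
$\pm2\pi iy$. If $(\nu_1,\nu_2)$ is the infinitesimal character, so that
$|\nu_j|\le|\mu_{v,j}|+O(1)$, then
\[E_{12}E_{21}=-(E_{11}-\nu_1-\tfrac12)(E_{11}-\nu_2-\tfrac12).\]
Hence $E_{21}w_v$ has norm $O(C_v)$. At a complex place the same applies
to the holomorphic and antiholomorphic copies of the Lie algebra. Let
$\mathcal B$ be the set of $b\in K_\infty$ such that each $b_v$ has
ordinary modulus at most $(UC_v)^{-1}$. It follows that (\ref{mass})
holds with $\xi=1/U$ for $W'(g)=W(g\bar n(b))-W(g)$, whenever
$b\in\mathcal B$.

If $\omega=|\cdot|^{-2iu}$ for some real $u$ we take this value of $u$,
and otherwise we take $u=0$. We fix a smooth non-zero $w_0\ge0$ supported
in $[1,2]$, and put $w(r)=(rw_0'(r)-iuw_0(r))/(1+|u|)$. The derivatives
of $w$ are bounded uniformly in $u$, and its Mellin transform satisfies
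$\tilde w(-iu)=0$ and $|\tilde w(1/2)|\gg1$. For $CU^{-3}\le M\le CU$ we
define
\[f(z\,n(x)a(y)\bar n(b)k)=\overline{\omega(z)\omega(k)}\,
\frac{M|y|}{D}\,w\Big(\frac{M|y|}{D}\Big)\]
when $z$ is central, $b\in\mathcal B$ and $k\in K_0(\fq)$, and we set
$f=0$ elsewhere. In these coordinates (\ref{unf}) holds with $c\,db$ in
place of the archimedean part of $dk$. With this value of $c$ we write
\[H=c\kappa\,{\rm vol}(\mathcal B)\,{\rm vol}(K_0(\fq))\frac MD
\gtrsim D^{1/2}U^{-d-3}.\]
Our choice of $w$ makes $\Eis(f)$ orthogonal to all one-dimensional
representations with central character $\overline\omega$. Since the
intertwining operators are unitary on the critical line, we deduce that
\begin{equation}\label{eisn}
\int_X|\Eis(f)|^2\le2\int_X\Eis(|f|^2)\ll H.
\end{equation}

We now consider
\[I=\int_X\varphi\,\E\,\Eis(f)=\frac Hh\Av_{b\in\mathcal B}
\int_{\A^\times}(W\overline{W_\E})(a(y)\bar n(b))\,
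w\Big(\frac{M|y|}{D}\Big)d^\times y.\]
We may remove $\bar n(b)$ from the argument of $W$ with an error
$\lesssim H/U$, by Cauchy's inequality, (\ref{mass}), and (\ref{ram})
with $s=1+\ep$. The components $y_v$ at infinity are then confined to
fixed compact sets, on which
$W_\E(a(y)\bar n(b))=(1+O(U^{-1}))W_\E(a(y))$. Thus
\begin{equation}\label{IS}
I-\frac{HD^{1/2}}{h}S(M)\lesssim\frac HU,\qquad
S(M)=\sum_\fm\frac{\lambda_\pi(\fm)\tau(\fm)}{N\fm}
V\Big(\frac{N\fm}{M}\Big),
\end{equation}
where
\[V(x)=\int_{K_\infty^\times}|y|^{1/2}\beta_\infty(y)\prod_vw_v(y_v)\,
w\Big(\frac{|y|}{x}\Big)d^\times y.\]
The function $V$ has bounded derivatives and is supported in a fixed
compact subset of $(0,\infty)$, and $|\tilde V(-1/2)|\gg1$.

We split $I$ as $I_0+I_1$, according as $g\in X_0$ or not. By
(\ref{unf}) and (\ref{mass}) we have
$\int_X|\varphi|^2\Eis(|f|)\lesssim H$. Hence
\begin{align*}
|I_0|^2&\le\int_X|\varphi|^2|\Eis(f)|\cdot\int_{X_0}\E^2|\Eis(f)|\\
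&\lesssim H\cdot D^{1/4-\eta/480}H^{1/2}\lesssim H^2U^{-2},
\end{align*}
by Lemma \ref{l1} and (\ref{eisn}). On the support of $\Eis(f)$ all the
heights $Y(\gamma g)$ are $O(M/D)$, by (\ref{had}). The set of $g$ having
a height in $[Y,2Y]$ carries $|\varphi|^2$-mass $\lesssim\kappa/Y$, again
by (\ref{unf}) and (\ref{mass}). Summing over dyadic $Y$ with
$\Delta\le Y\ll M/D$, we see from (\ref{pt}) and (\ref{eisn}) that
\[|I_1|^2\lesssim H\sum_Y\frac{\kappa}{Y}D^{1/2}(Y+Y^{-1})
\lesssim H\Delta^{-2}\lesssim H^2U^{-2}.\]
It now follows from (\ref{IS}) that $S(M)\lesssim1/U$ for
$CU^{-3}\le M\le CU$. For smaller $M$ we have $S(M)\lesssim1$, by
(\ref{rs}).

The Hecke relations show that
\[S_1(M):=\frac1{2\pi i}\int_{(1)}L(1+s,\pi)^2\tilde V(s)M^sds
=\sum_{(\fe,\fq)=1}\frac{\omega(\fe)}{N\fe^2}
S\Big(\frac{M}{N\fe^2}\Big).\]
On splitting the sum at $N\fe=U$ we find that $S_1(M)\lesssim1/U$ for
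$C/U\le M\le CU$. For all $M$ we have $S_1(M)\lesssim\min(1,C/M)$, as one
sees by moving the line to $\Re(s)=\ep$ or to $\Re(s)=-1-\ep$, and using
(\ref{rs}) and the functional equation. Thus
\[\tilde V(-1/2)L(1/2,\pi)^2=\int_0^\infty S_1(M)M^{1/2}\frac{dM}{M}
\lesssim C^{1/2}U^{-1/2},\]
which is Theorem \ref{t2}.
\bigskip

We shall prove Lemma \ref{l1} by a spectral expansion. Let $\sigma$ run
over the cuspidal and the unitary Eisenstein representations of
$\PGL_2(\A)$ which have a $\KK$-fixed vector $\varphi_\sigma$. Their
Hecke eigenvalues are real. We normalize the Whittaker function of
$\varphi_\sigma$ in the same way as $W_\E$, so that
\begin{equation}\label{norm}
\int_{\A^\times}W_\sigma(a(y))|y|^{s-1/2}d^\times y
=D^{s-1/4}L^*(s,\sigma).
\end{equation}
For $\KK$-invariant $F\in L^2(X)$ we then have
\[\|F\|^2=\sum_{\chi^2=1}|\langle F,\chi\circ\det\rangle|^2
+\int|\langle F,\varphi_\sigma\rangle|^2d\sigma,\]
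with the measure $d\sigma$ as follows. A cuspidal $\sigma$ has mass
$\|\varphi_\sigma\|^{-2}$. The Rankin--Selberg method gives
\[\|\varphi_\sigma\|^2=\frac{cD^{1/2}}{h\zeta_K(2)}
{\rm Res}_{s=1}L^*(s,\sigma\times\sigma),\]
and the gamma factor decays exponentially in the archimedean parameters.
Hence this mass is $\gtrsim1$, uniformly in $\sigma$. If $\sigma$ is
induced from an unramified character $\chi$, then $\varphi_\sigma$ is
$D^{1/4}L^*(1,\chi^2)E(g,\chi,1/2)$, up to a factor of modulus one, and
\begin{equation}\label{pl}
d\sigma=\frac{d\chi}{4\pi\kappa D^{1/2}|L^*(1,\chi^2)|^2}.
\end{equation}
We write $\Sigma$ for the set of all $\sigma$ other than those induced
from principal characters, and we put
\[\Lambda(\sigma)=L^*(1/2,\sigma),\qquad
\Upsilon(\sigma)=\frac1R\sum_\fl\lambda_\sigma(\fl)^2.\]
We always have $\Lambda(\sigma)\ge0$. For cuspidal representations of
$\PGL_2$, over any number field, this is a theorem of Guo \cite{Guo}. In
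the Eisenstein case $\Lambda(\sigma)=|L^*(1/2,\chi)|^2$.

\begin{lemma}\label{l2}
We have
\[\int_\Sigma\Lambda(\sigma)^3d\sigma\lesssim D^{3/2},\]
and $\Upsilon(\sigma)\Lambda(\sigma)\lesssim D^{1/2}P^{-1/12}$ uniformly
for $\sigma\in\Sigma$.
\end{lemma}

To deduce Lemma \ref{l1}, let $F_0$ equal $\E^2$ on $X_0$ and vanish
elsewhere. The Hecke operator $T_\fl$, with eigenvalues
$\lambda_\sigma(\fl)$, is $N\fl^{-1/2}$ times a sum of $N\fl+1$ right
translations. Since $F_0\ge0$ we may discard the cross terms in
$(T_\fl F_0)^2$, and we obtain
\begin{equation}\label{pos}
\|F_0\|\le\|T_\fl F_0\|.
\end{equation}

We compare $F_0$ with the rapidly decreasing function
\[F=\E^2-\Eis(\E_0(Y)^2\,1_{Y>\Delta}).\]
Let $m=\Eis(1_{Y>\Delta})$. Where $m=0$ we have $F=F_0$. Where $m=1$ we
have $F=(2\E_0+\E_1)\E_1$, evaluated at the representative of height
greater than $\Delta$. This region contributes $\lesssim\Delta^{-2}$ to
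$\|F-F_0\|^2$, by (\ref{unf}), (\ref{pt}), and (\ref{ram}) with
$s=1+\ep$. Where $m\ge2$ all heights are below $1/\Delta$, so that
$F\lesssim mD^{1/2}/\Delta$. We may majorize $1_{Y>\Delta}$ by
$(Y/\Delta)^2$ on the non-trivial cosets, giving
\[\int_Xm(m-1)\le\kappa\int_\Delta^\infty
\frac{\theta(2)}{\Delta^2Y}\,\frac{dY}{Y^2}\lesssim D^{-1}\Delta^{-4}.\]
Thus $\|F-F_0\|^2\lesssim\Delta^{-6}$. The operators $T_\fl$ have norm
$O(P^{1/2})$, and so (\ref{pos}) yields
\begin{equation}\label{FF}
\|F_0\|^2\lesssim P\Delta^{-6}
+P\sum_{\chi^2=1}|\langle F,\chi\circ\det\rangle|^2
+\int\Upsilon(\sigma)|\langle F,\varphi_\sigma\rangle|^2d\sigma.
\end{equation}

When $\sigma$ is cuspidal we may replace $F$ by $\E^2$ and unfold one
factor $\E$. The unramified Rankin--Selberg integral then gives
\begin{equation}\label{coef}
|\langle F,\varphi_\sigma\rangle|=c\frac\kappa hD^{1/4}\Lambda(\sigma)^2
\ll D^{-3/4}\Lambda(\sigma)^2.
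\end{equation}
For the rest of the spectrum we argue as in Zagier \cite{Za}. When
$\Re(s)>1$ we unfold $E(g,\chi,s)$ against the constant term of $F$. By
(\ref{ram}) this gives
\begin{equation}\label{zag}
\int_XF(g)E(g,\chi,s)\,dg=c\frac\kappa h\overline{\chi(\partial)}
D^{s-1/2}\frac{L^*(s,\chi)^4}{L^*(2s,\chi^2)}
\end{equation}
if $\chi$ is not principal. For $\chi=1$ one must add
\begin{equation}\label{extra}
\kappa\int_0^\Delta\E_0(Y)^2Y^{s-2}dY
-\kappa\theta(s)\int_\Delta^\infty\E_0(Y)^2Y^{-s-1}dY.
\end{equation}
These formulae persist under analytic continuation. Taking $s=1/2$ we
see that (\ref{coef}) holds for all $\sigma\in\Sigma$. If $\chi^2=1$ the
residue of $E(g,\chi,s)$ at $s=1$ is $\kappa\chi(\det g)$. Hence
$\langle F,\chi\circ\det\rangle$ vanishes for $\chi\neq1$, while
integration round $|s-1|=\ep$ shows that $\langle F,1\rangle\lesssim1$.

Finally take $\chi=1$ and $\Re(s)=1/2$. The right side of (\ref{zag}) is
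then $\lesssim D^{-2\eta}/|s|$, by (\ref{lind}) and (\ref{zsub}). Since
$|\theta(s)|=1$, the continuation of the elementary expression
(\ref{extra}) is $\lesssim\Delta^{1/2}/|s|$. The principal characters
therefore contribute $\lesssim D^{1/2}(D^{-4\eta}+\Delta)$ to
(\ref{FF}). By Lemma \ref{l2} the set $\Sigma$ contributes
\[\ll D^{-3/2}\int_\Sigma\Upsilon\Lambda^4d\sigma
\lesssim D^{1/2}P^{-1/12}=D^{1/2-\eta/240}.\]
This is the largest of our bounds, and Lemma \ref{l1} follows.
\bigskip

Lemma \ref{l2} depends in its turn on a mean value estimate for $\GL_1$.
Let $G(\chi)$ be the modulus of the gamma factor of $L(s,\chi)$ at
$s=1/2$, which decays exponentially in each $t_v$. We write
\[\Omega(\ff)=\int|L(1/2,\chi)|^4G(\chi)^3d\chi,\]
the integral being over the non-principal characters of conductor $\ff$.

\begin{lemma}\label{l3}
For $1\le Q\le D^{1/20}$ we have
$\sum_{N\ff\le Q}\Omega(\ff)\lesssim DQ$.
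\end{lemma}

We assume this for the moment and prove Lemma \ref{l2}. Fix a prime
$\fp$ above $2$, with norm $p\le2^d$ and uniformizer $\varpi$. Let $n_0$
be the identity and let $n_1=n(\varpi^{-1})\in\GL_2(K_\fp)$. We put
\[\ell_Y(\sigma)=\Av_{|y|=Y}\varphi_\sigma(a(y)),\qquad
m_Y(\sigma)=\ell_Y(\sigma)-\Av_{|y|=Y}\varphi_\sigma(a(y)n_1).\]
If $\sigma\in\Sigma$, the constant term of $\varphi_\sigma$ contributes
nothing to these means. Thus (\ref{norm}) gives
\[\int_0^\infty\ell_Y(\sigma)Y^{s-1/2}\frac{dY}{Y}
=h^{-1}D^{s-1/4}L^*(s,\sigma).\]
Translation by $n_1$ multiplies $W_\sigma(a(y))$ by $e(y_\fp/\varpi)$.
This is $1$ if $\fp$ divides the ideal of $\partial y$, and otherwise has
mean $-1/(p-1)$. The corresponding transform of $m_Y$ therefore has an
extra factor $p(p-1)^{-1}L_\fp(s,\sigma)^{-1}$, so that
\[\ell_Y=(1-p^{-1})\sum_{j\ge0}\lambda_\sigma(\fp^j)p^{-j/2}m_{p^jY}.\]
We also have $\ell_Y=\ell_{1/Y}$, by invariance under the Weyl element.
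Consequently
\begin{equation}\label{Lm}
\Lambda(\sigma)\lesssim D^{1/4}\int_1^\infty|m_Y(\sigma)|\frac{dY}{Y}
\qquad(\sigma\in\Sigma).
\end{equation}
Mellin inversion on $\Re(s)=1+\ep$ shows that
$m_Y\lesssim D^{1/4}Y^{-1/2}$ for $Y\ge1$, uniformly in $\sigma$. Hence
the range $Y\ge P$ may be omitted from (\ref{Lm}) whenever
$\Lambda(\sigma)\ge D^{1/2}P^{-1/3}$.

On the set of all $\sigma$ we now define the positive measure
\[d\mu_Y=D^{-1}\Lambda(\sigma)L_\fp(1/2,\sigma)^{-2}|m_Y(\sigma)|^2
d\sigma,\]
noting that $L_\fp(1/2,\sigma)\asymp1$. We claim that
\begin{equation}\label{c1}
\int d\mu_Y\lesssim\min(1,D^4/Y)\qquad(Y\ge1)
\end{equation}
and
\begin{equation}\label{c2}
\sum_{\fl\neq\fl'}\left|\int\lambda_\sigma(\fl\fl')\,d\mu_Y\right|
\lesssim P\qquad(1\le Y\le P).
\end{equation}

The first assertion of Lemma \ref{l2} follows from (\ref{Lm}) and
(\ref{c1}), by Minkowski's inequality. For the second, let
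$\mathcal A(\sigma)=\sum_\fl\pm\lambda_\sigma(\fl)$ with any fixed choice
of signs. Then (\ref{rs}), (\ref{c1}) and (\ref{c2}) give
$\int\mathcal A^2d\mu_Y\lesssim P^{11/9}$ for $1\le Y\le P$, whence
\begin{equation}\label{amp}
\int_{\sigma\in\Sigma,\ \Lambda(\sigma)\ge D^{1/2}P^{-1/3}}
\mathcal A^2\Lambda^3d\sigma\lesssim D^{3/2}P^{11/9}.
\end{equation}
Suppose that $\Upsilon\Lambda\ge D^{1/2}P^{-1/12}$ at some
$\sigma_0\in\Sigma$, and choose the signs so that
$\mathcal A(\sigma_0)=\sum|\lambda_{\sigma_0}(\fl)|$. Since
$\Upsilon\ll P^{2/9}$, the point $\sigma_0$ lies in the range of
(\ref{amp}). If $\sigma_0$ is cuspidal it has mass $\gtrsim1$, and
$\mathcal A\gg R\Upsilon P^{-1/9}$. Thus
\[(\Upsilon\Lambda)^3\lesssim\Upsilon D^{3/2}P^{-5/9}\ll D^{3/2}P^{-1/3},\]
which is a contradiction for large $D$.

If $\sigma_0$ is induced from $\chi$ then $\Upsilon\le4$ and
$\mathcal A\ge R\Upsilon/2$. By convexity both $\Lambda$ and its
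derivative along the line $\chi|\cdot|^{it}$ are $\lesssim D^{1/2}$, and
in particular $\Upsilon(\sigma_0)\gtrsim P^{-1/12}$. The derivative of
$\mathcal A$ is $\lesssim R$. Hence $\Lambda$ and $\mathcal A$ keep at
least half their values throughout $|t|\le P^{-1/6}$. On this line
$L^*(1+2it,\chi^2)$ has at most one pole $t_0$, and is
$\lesssim1+|t-t_0|^{-1}$. Thus (\ref{pl}) gives our interval a mass
$\gtrsim P^{-1/2}$. Now (\ref{amp}) yields
$(\Upsilon\Lambda)^3\lesssim D^{3/2}P^{-5/18}$ at $\sigma_0$, and this is
again a contradiction.

It remains to establish (\ref{c1}) and (\ref{c2}). Let $\fn$ be $(1)$ or
$\fl\fl'$. We define a Schwartz function $\Phi=\prod\Phi_v$ of the matrix
$x=\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)
\in M_2(\A)$. Away from $\fn\fp$ we take
$\Phi_v=\prod_i\phi_{0,v}(x_i)$. If $\fl\mid\fn$ has norm $l$, we let
$\Phi_\fl$ be supported on $M_2(\OO_\fl)$ and equal there to
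$l^{1/2}(1_{\fl|\det x}+l\,1_{\fl|x})$. This is $l^{1/2}$ times the
number of sublattices of index $l$ in $\OO_\fl^2$ which contain the
columns of $x$. With $\KK_\fp=\GL_2(\OO_\fp)$ we put
\[\Phi_\fp=1_{\KK_\fp}-p^{-2}1_{\KK_\fp a(\varpi^{-1})\KK_\fp}
+p^{-3}1_{\varpi^{-1}\KK_\fp}.\]
We use the Haar measure on $\GL_2(\A)$ which gives each $\GL_2(\OO_v)$
measure $1$. The induced measure on $X$ has total mass
$cD^{1/2}h/\kappa$, by (\ref{unf}). For large $\Re(s)$, convolution with
$\Phi(x)|\det x|^{s+1/2}$ multiplies $\varphi_\sigma$ by the
Godement--Jacquet integral \cite{GoJ}, which in our case is
\[z(s,\sigma)=c\,\lambda_\sigma(\fn)N\fn^{1/2-s}
\frac{L^*(s,\sigma)}{L_\fp(s,\sigma)L_\fp(1-s,\sigma)}.\]
Indeed the local integral at $\fp$ is
$1-\lambda_\sigma(\fp)p^{s-1}+p^{2s-2}$. The function $z(s,\sigma)$ is
entire for every $\sigma$, since the factors at $\fp$ cancel the poles
which occur for principal characters.

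The quotient of the local integral at $\fp$ by $L_\fp(s,\sigma)$ is
symmetric under $s\mapsto1-s$. By the local functional equation and the
Satake isomorphism, $\Phi_\fp$ is therefore its own Fourier transform for
an unramified additive character. The other places may be treated in the
same way, or directly. For the pairing $e({\rm tr}(xx'))$ we find that
\begin{equation}\label{sd}
\hat\Phi(x)=|t_\fn|^2\Phi(t_\fn x),
\end{equation}
where $t_\fn$ is $\partial$ times an idele generating $\fn$. Now put
\[\Psi(x)=\sum_{i,j=0}^1(-1)^{i+j}\Phi(n_i^{-1}xn_j).\]
Then $\Psi$ also satisfies (\ref{sd}), and both $\Psi$ and $\hat\Psi$
vanish on singular matrices. Moreover
\begin{equation}\label{van}
\int_\A\Psi\begin{pmatrix}x_1&x_2\\0&x_4\end{pmatrix}dx_2=0,
\end{equation}
since on such matrices $n_1$ merely translates $x_2$.

Let
\[\Theta(r)=\Av_{|t|=r}\Av_{|y|=|y'|=Y}\sum_{\alpha\in M_2(K)}
\Psi\big(t\,a(y)^{-1}\alpha\,a(y')\big).\]
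By Poisson summation $r^2\Theta(r)$ is invariant under
$r\mapsto(DN\fn\,r)^{-1}$, and by (\ref{gap}) it decays rapidly as
$r\to\infty$. We evaluate the kernel of our convolution operator at the
points $a(y)n_i$ and $a(y')n_j$, take the alternating sum, and average.
The one-dimensional representations drop out of its spectral expansion,
and we are left with
\[\frac{cD^{1/2}h^2}{\kappa}\int_0^\infty\Theta(r)r^{2s+1}\frac{dr}{r}
=\int z(s,\sigma)|m_Y(\sigma)|^2d\sigma.\]
Both sides are entire. On the right this is because $z(s,\sigma)$ decays
exponentially in the archimedean parameters of $\sigma$, locally
uniformly in $s$, while $|m_Y|^2d\sigma$ has polynomial growth. Taking
$s=1/2$, and writing $\rho=D^{1/2}r$, we conclude that
\begin{equation}\label{geo}
\int\lambda_\sigma(\fn)\,d\mu_Y\lesssim
\int_{N\fn^{-1/2}}^\infty\rho^2|\Theta(r)|\frac{d\rho}{\rho}.
\end{equation}
The entries of the matrix occurring in $\Theta(r)$ are $\alpha_it_i$,
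where the idele classes $t_1,\ldots,t_4$ have norms
\[(r_1,r_2,r_3,r_4)=(r,\,r/Y,\,rY,\,r)\]
and are uniformly distributed subject to $t_1t_4=t_2t_3$.

We first dispose of the case in which $\Xi=\max(r,Y)\ge D^4$. Here
$r_3\ge\Xi^{3/4}$, so that the terms with $\alpha_3\neq0$ contribute
$O(\Xi^{-10})$, by (\ref{gap}). If $r\ge\Xi^{1/4}$ the same holds for the
terms with $\alpha_1\neq0$, and the remaining matrices are singular. If
$r<\Xi^{1/4}$ then $r_2\le\Xi^{-3/4}$, and we apply Poisson summation in
$\alpha_2$. The zero frequency vanishes by (\ref{van}), and the others
are covered by (\ref{gap}). Thus $\Theta(r)\ll\Xi^{-10}$. This proves
(\ref{c1}) for $Y\ge D^4$, and allows us to assume that $r,Y\le D^4$. The
range in (\ref{geo}) then has logarithmic length $O(\log D)$, and it is
enough to estimate $\rho^2\Theta(r)$.

We write $\Psi$ as a linear combination of products
$\phi_1(x_1)\cdots\phi_4(x_4)$. At $\fp$ we use the characteristic
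functions of the cosets of $\fp^3$ in $\fp^{-3}$, which requires $O(1)$
terms. At $\fl\mid\fn$ we use the identity
\begin{equation}\label{dec}
\Phi_\fl=l^{1/2}\Big\{\frac1{l-1}\sum_\psi\psi(x_1x_4)
\overline{\psi}(x_2x_3)+1_{\fl|x_1x_4}1_{\fl|x_2x_3}
+l\,1_{\fl|x}\Big\},
\end{equation}
in which $\psi$ runs over the characters of $(\OO/\fl)^\times$, extended
by zero. We expand the middle term by inclusion--exclusion, into nine
products, each having at least two conditions $\fl\mid x_i$. In all, the
moduli of our coefficients have sum $O(N\fn^{3/2})$.

Let $\vartheta_i(\chi)$ be the mean of
$\chi(t)\sum_{\alpha\in K}\phi_i(\alpha t)$ over $|t|=r_i$. By Fourier
expansion on the compact group of idele classes of norm $1$, each product
contributes
\begin{equation}\label{four}
\sum_\chi\vartheta_1(\chi)\vartheta_2(\overline\chi)
\vartheta_3(\overline\chi)\vartheta_4(\chi)
\end{equation}
to $\Theta(r)$. Here $\chi$ runs over the characters of conductor
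dividing $\fn\fp^6$, taken modulo principal characters.

If $\chi$ is not principal, Mellin inversion gives
\[|\vartheta_i(\chi)|\le h^{-1}r_i^{-1/2}\int_{-\infty}^\infty
|Z(\phi_i,\chi,1/2+it)|\,dt.\]
The Tate integral is $O(|L^*(1/2+it,\chi)|)$, and one gains a factor
$l^{-1/2}$ if $\phi_i$ includes the condition $\fl\mid x_i$. For a given
$\chi$ only one $\psi$ in (\ref{dec}) can contribute. Each of the three
parts of (\ref{dec}) therefore produces a factor $O(l^{-1/2})$. We have
$\prod r_i^{1/2}=r^2$, and the integral of $G^{1/3}$ along any line is
$O(1)$. Thus H\"older's inequality shows that the non-principal
characters contribute
\begin{equation}\label{np}
\lesssim N\fn^{-1/2}D^{-1}\sum_{\ff|\fn\fp^6}\Omega(\ff)
\end{equation}
to $\rho^2\Theta(r)$. By Lemma \ref{l3} this is $\lesssim1$ when
$\fn=(1)$. To sum it over $\fn=\fl\fl'$ we apply Lemma \ref{l3}
separately to the $\ff$ divisible by two, one or none of the primes
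$\fl,\fl'$. The total is $\lesssim P^{-1}(P^2+RP+R^2)\ll P$, as required.

We turn to the term $\chi=1$ in (\ref{four}). Here
$\vartheta_i(1)=\phi_i(0)+\vartheta_i'$, where
\[\vartheta_i'=\frac1{2\pi ih}\int_{(2)}Z(\phi_i,1,s)r_i^{-s}ds.\]
Put $\rho_i=D^{1/2}r_i$. The line $\Re(s)=1+\ep$ gives
$\vartheta_i'\lesssim\rho_i^{-1}$, with a gain of $l^{-1}$ if $\phi_i$
includes the condition $\fl\mid x_i$. The pole at $s=1$ contributes
$M_i=r_i^{-1}\int_\A\phi_i\ll\rho_i^{-1}$. Using convexity on the line
$\Re(s)=\ep$, and (\ref{lind}) on the line $\Re(s)=1-\eta$, we find that
\begin{equation}\label{err}
\vartheta_i'-M_i\lesssim\min(1,\,D^{-\eta/2}\rho_i^{\eta-1}).
\end{equation}
We multiply out, and sort the terms according to the set $J$ of indices
for which $\phi_i(0)$ is chosen. Since $\Psi$ vanishes on singular
matrices, the only sets to survive the summation over our products are
$\{1,4\}$, $\{2,3\}$ and those with at most one element. The first two
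contribute $\lesssim N\fn^{-1/2}$ to $\rho^2\Theta(r)$, by (\ref{dec})
and the relation $\rho_1\rho_4=\rho_2\rho_3=\rho^2$. This is satisfactory
for both (\ref{c1}) and (\ref{c2}).

Suppose that $\#J\le1$ and $\fn=(1)$, so that $\rho\ge1$. The bounds
$\vartheta_i'\lesssim\rho_i^{-1}$ give a contribution $\lesssim1$ unless
$J=\{3\}$. In that case (\ref{van}) allows us to replace $\vartheta_2'$
by $\vartheta_2'-M_2$, and the contribution is $\lesssim1$ by
(\ref{err}). This completes the proof of (\ref{c1}).

Suppose lastly that $\#J\le1$, that $\fn=\fl\fl'$ and that $Y\le P$, so
that $P\rho\gg1$. If we replace every $\vartheta_i'$ by $M_i$ we get a
multiple of the integral of $\Psi$ over $M_2(\A)$ or over a coordinate
hyperplane. This is $\hat\Psi(0)$, or the integral of $\hat\Psi$ along a
coordinate axis, and so it vanishes. Both $M_i$ and
$D^{\eta/2}(\vartheta_i'-M_i)$ are $\lesssim P^2(P\rho)^{\eta-1}$, and
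each product has three or four such factors. The error made in the
replacement is therefore
\[\lesssim N\fn^{3/2}\rho^2D^{-\eta/2}P^8(P\rho)^{3\eta-3}
\ll P^9D^{-\eta/2}=P^{-1}.\]
On summing over $\fl$ and $\fl'$ we obtain (\ref{c2}), and hence
Lemma \ref{l2}.
\bigskip

Our last task is to prove Lemma \ref{l3}, and we begin with a second
moment. Given $\ff$ of norm at most $Q$, let $\phi$ be obtained from
$\phi_0$ by taking the characteristic function of $1+\ff\OO_v$ at each
$v\mid\ff$. If $\chi$ has conductor $\ff$ then
$|L^*(1/2,\chi)|\le N\ff\,|Z(\phi,\chi,1/2)|$. By Tate's functional
equation
\[\int|Z(\phi,\chi,1/2)|^2d\chi
=\int Z(\phi,\chi,1/2)Z(\hat\phi,\chi,1/2)\,d\chi,\]
the integrals being over all characters. We move from $\Re(s)=1/2$ to
$\Re(s)=2$. The only pole comes from $\chi=1$ and $s=1$. Its residue is
$\lesssim D^{1/2}$, since $Z(\phi,1,s)\lesssim1$ and
$Z(\hat\phi,1,s)\lesssim D^{1/2}$ on the circle $|s-1|=\ep$. By Fourier
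inversion on $\A^\times/K^\times$ the new integral equals
$2\pi h\sum_{\alpha\in K^\times}(\phi*\hat\phi)(\alpha)$. However
$\phi\le\phi_0$ and
$|\hat\phi(x)|\le D^{-1/2}N\ff^{-1}\phi_0(tx)$, for an idele $t$ of norm
$(DN\ff)^{-1}$. Thus the sum over $\alpha$ is $\lesssim1$, by
(\ref{beta}). Summing over $\ff$ we deduce that
\begin{equation}\label{sec}
\int|L(1/2,\chi)|^2G(\chi)^2d\chi\lesssim D^{1/2}Q^3,
\end{equation}
where from now on $\chi$ is non-principal, with conductor of norm at most
$Q$.

Let $\mathcal S$ be the set of $\chi$ for which
$|L(1/2,\chi)|^2G(\chi)>D^{1/2}Q^{-2}$. The remaining characters
contribute $\lesssim DQ$ to the sum in the lemma, by (\ref{sec}). The
convexity bound gives $|L(1/2,\chi)|^2\lesssim(DQ/G(\chi))^{1/2}$, whence
$G(\chi)\gtrsim Q^{-5}$ on $\mathcal S$. It follows that $t_v\ll\log D$
there, and (\ref{sec}) shows that $\mathcal S$ has measure
$\lesssim Q^{10}\le D^{1/2}$.

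This is small enough for the Hal\'asz--Montgomery method to apply. Let
$M=D^{1+\ep}Q$. For $\chi,\chi'\in\mathcal S$ we have
\[\sum_\fm\chi(\fm)\overline{\chi'(\fm)}e^{-N\fm/M}\lesssim
D^{1/2}Q+M|\Gamma(1+it)|,\]
as one sees by moving the Mellin integral to $\Re(s)=\ep$. The second
term is present only when $\chi'=\chi|\cdot|^{it}$. The integral of the
right hand side over $\chi'\in\mathcal S$ is $\lesssim M$. Hence, by
duality and Schur's test,
\[\int_{\mathcal S}\Big|\sum_{N\fm\le x}\tau(\fm)\chi(\fm)\Big|^2d\chi
\lesssim M\sum_{N\fm\le x}\tau(\fm)^2\lesssim Mx\qquad(1\le x\le M).\]
The approximate functional equation \cite[Theorem 5.3]{IK} for
$L(s,\chi)^2$, followed by partial summation, shows that
\[|L(1/2,\chi)|^2\lesssim1+\int_1^M
\Big|\sum_{N\fm\le x}\tau(\fm)\chi(\fm)\Big|\frac{dx}{x^{3/2}}
\qquad(\chi\in\mathcal S).\]
Minkowski's inequality now gives
$\int_{\mathcal S}|L(1/2,\chi)|^4d\chi\lesssim DQ$. This proves
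Lemma \ref{l3}, and with it the two theorems.

\end{document}
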